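# Fixed-parameter approximation of fractional hypertree width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give the first fixed-parameter approximation algorithm for fractional hypertree width on arbitrary hypergraphs. If the width is at most $k$, it finds a decomposition of width $O(k^2)$ in time $2^{O(k^2\log k)}\|H\|^{O(1)}$. It follows that width $O(k^3\log^2k)$ is attainable in polynomial time. We also show that approximation within any constant factor is W[1]-hard. On semi-ladder-free hypergraphs, however, a constant factor is attainable in fixed-parameter time, for both fractional and generalized hypertree width. The algorithms for this class adapt the extract-and-narrow scheme that Dreier, Ganian, Gründel, Sharma and Wietheger developed for SAT backdoors.

## 1. Introduction

Let $H=(V,E)$ be a hypergraph in which every vertex lies in an edge. Put $n=|V|$, $m=|E|$ and $\|H\|=n+m$. For $X\subseteq V$, let $\rho(X)$ be the least number of edges covering $X$. Let $\rho^*(X)$ be the least total weight of a nonnegative edge weighting that gives every vertex of $X$ weight at least 1.

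The *fractional hypertree width* $\mathrm{fhw}(H)$ is the minimum, over tree decompositions of $H$, of the largest value of $\rho^*$ on a bag [7]. Using $\rho$ instead gives the *generalized hypertree width* $\mathrm{ghw}(H)$. Constraint satisfaction problems and Boolean conjunctive queries can be solved in polynomial time given a decomposition of bounded fractional width, so one wants to find such decompositions efficiently.

An algorithm *achieves width $g(k)$* if, given $H$ and an integer $k\ge1$, it either returns a decomposition of width at most $g(k)$ or correctly reports that the width of $H$ exceeds $k$.

### Previous results

Deciding $\mathrm{fhw}(H)\le2$ is NP-hard [6]. Marx [13] achieved fractional width $O(k^3)$ in time $\|H\|^{O(k^3)}$. The best known general algorithms are due to Korchemna, Lokshtanov, Saurabh, Surianarayanan and Xue [9]. They achieve

- width $O(k\log^2k)$ in time $n^k\|H\|^{O(1)}$, and
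- width $O(k\log k\log n)$ in polynomial time.

In each of these algorithms, either the exponent grows with $k$ or the width grows with $n$. To our knowledge, it was open whether any width $g(k)$ can be achieved in time $f(k)\|H\|^{O(1)}$.

Bonnet [1] recently proved that approximating treewidth within any constant factor is NP-hard, and this carries over to fhw. It gives no lower bound for fixed-parameter algorithms, since treewidth itself is fixed-parameter tractable.

For ghw, a reduction from Set Cover rules out fixed-parameter approximation in general unless FPT = W[1] (see [10]), so the input must be restricted. When any two edges share at most $\eta$ vertices, Lanzinger and Razgon [10] achieve width $O(k^2(k+\eta))$ in fixed-parameter time, and they ask for a subcubic bound. A partial answer in [9] gives width $O(\eta k^2\log k\log(\eta k))$ in polynomial time.

For bounded incidence degeneracy, [9] approximates fhw within a factor $O(\log k)$. Fixed-parameter constant-factor approximations of both widths are known for bounded rank [15]. Exact fixed-parameter algorithms are known when both rank and degree are bounded [11].

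### New results

All our algorithms are deterministic.

**Theorem 1.** On arbitrary hypergraphs one can achieve fractional hypertree width

- **(a)** $24k^2+6k+2$ in time $2^{O(k^2\log k)}\|H\|^{O(1)}$;
- **(b)** $O(k^3\log^2(k+1))$ in time $\|H\|^{O(1)}$;
- **(c)** $18k+2$ in time $2^{O(k^2\log k)}n^k\|H\|^{O(1)}$.

Parts (a) and (b) settle the question above. Part (c) improves the ratio $O(\log^2k)$ of [9] to a constant. Unless FPT = W[1], no fixed-parameter algorithm has a constant ratio:

**Theorem 2.** For every constant $C\ge1$, distinguishing $\mathrm{fhw}(H)\le k$ from $\mathrm{fhw}(H)>Ck$ is W[1]-hard with parameter $k$.

A *semi-ladder of height $d$* consists of vertices $v_1,\dots,v_d$ and edges $e_1,\dots,e_d$ such that $v_a\notin e_a$ for all $a$, and $v_a\in e_b$ whenever $a<b$. A hypergraph without one is *$d$-semi-ladder-free*. If any $c$ distinct edges share at most $\eta$ vertices, then $H$ is $(c+\eta+1)$-semi-ladder-free. The notion therefore covers bounded rank, bounded degree, bounded intersection and bounded multi-intersection.

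**Theorem 3.** On $d$-semi-ladder-free hypergraphs one can achieve generalized hypertree width $3k+1$, and fractional hypertree width $12k+2$, in time $f(k,d)\|H\|^{O(1)}$ for a computable $f$.

This answers the question of Lanzinger and Razgon with a linear bound. The bound is independent of $d$ and holds on a larger class of hypergraphs.

### The method and its sources

Dreier et al. [4] find SAT backdoors by alternating two steps. An *extractor* produces a small set of vertices, one of which must interact with the unknown solution. A *progressor* uses that vertex to narrow a candidate set, without committing to any member of it. The process is short because a long run of narrowings would build a semi-ladder. Their progressor builds on Guillemot [8], and the algorithmic use of semi-ladders goes back to Fabiański et al. [5].

Section 4 applies this scheme to separators. It uses the progressor directly, with hyperedges in place of literals.

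In arbitrary hypergraphs semi-ladders can be long, so Section 3 uses a different argument, which resembles the scheme in reverse. Its extractor produces a small set containing a vertex *outside* the unknown separator. We guess the side of that vertex and narrow the set of vertices whose side is still unknown. A long run would now build a large independent set, which a bag of small fractional cover number cannot contain.

We also borrow the following tools.

- The outer recursion is that of Robertson and Seymour [16].
- Iterative compression and halving of an auxiliary decomposition were used for ghw in [10].
- Confining a separator to a few bags appears in [3, 9]. Fixing sides through independent sets and then rounding an LP appears in [3].
- Our extractor uses weight doubling, as in [2].
- Lemma 13 is an analogue of the anti-isolation lemma for graph cuts (see [14]).

## 2. Preliminaries

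Let $G$ be the primal graph of $H$, in which two vertices are adjacent if they share an edge. Paths, components and neighbourhoods refer to $G$. The tree decompositions $(T,\beta)$ of $H$ are those of $G$, and every clique lies in a bag. Decompositions given to our procedures have $O(n)$ nodes. By duplicating bags, we assume they are rooted with at most two children per node.

Write $\alpha(X)$ for the independence number of $G[X]$. Both $\rho$ and $\rho^*$ are monotone and subadditive. Summing covering constraints gives the following bound.

> **Packing bound.** If a list of $p$ vertices of $X$, with repetitions allowed, has at most $q$ terms in each edge, then $\rho^*(X)\ge p/q$.

In particular, $\alpha(X)\le\rho^*(X)\le\rho(X)$. We may assume $k\le m$.

A *labelling* is a triple $A=(A_1,A_2,A_3)$ of vertex sets, not necessarily disjoint. Vertices of $A_i$ are *terminals* with *label* $i$. Unions of labellings are taken coordinatewise.

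A *side map* on $U\setminus X$ is a function $\chi:U\setminus X\to\{1,2,3\}$ that takes equal values on adjacent vertices. It *agrees* with $A$ if it takes the value $i$ on every vertex of $A_i$ in its domain. We say that $X$ *cuts $A$ in $U$* if some side map on $U\setminus X$ agrees with $A$.

Equivalently, $X$ meets every *bad path* in $G[U]$. A bad path is a path from $A_i$ to $A_j$ with $i\ne j$, and it may consist of a single vertex. A shortest bad path in any induced subgraph is an induced path and has no terminal as an inner vertex.

The next three lemmas are standard.

**Lemma 4.** Suppose we are given a tree decomposition and a family of cliques with nonnegative weights of total at most $b$. Then there are a bag $X$ and a side map $\chi$ on $V\setminus X$ such that, for each $i$, the cliques meeting $\chi^{-1}(i)$ weigh at most $b/2$.

*Proof.* Assign each clique to a node whose bag contains it. Let $X$ be the bag of a weighted centroid $t$. The cliques meeting a given component of $G-X$ are all assigned within one component of $T-t$, so they weigh at most $b/2$. Each clique meets at most one component of $G-X$.

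Start with one group per component. While more than three groups remain, merge the two lightest. The merged group weighs at most $b/2$. ∎

**Lemma 5.** In any tree decomposition, every set $X$ is contained in the union of at most $\alpha(X)$ bags.

*Proof.* Choose $v\in X$ whose topmost node $t$ is deepest. Then $\beta(t)$ contains $v$ and all its neighbours in $X$. Remove $\beta(t)$ from $X$ and repeat. The chosen vertices are independent. ∎

Let $H[U]$ be the hypergraph on $U$ whose edges are the nonempty sets $e\cap U$. Passing to $H[U]$ preserves $\rho$ and $\rho^*$ on subsets of $U$. It preserves semi-ladder-freeness and does not increase either width.

**Lemma 6.** Let $\mu\in\{\rho,\rho^*\}$, and measure width by $\mu$. Let $b,s\ge1$. Suppose a procedure receives a hypergraph $H$, a decomposition of width at most $b+s+1$, and a set $W$ with $\mu(W)\le b$. Suppose it either correctly reports that the width of $H$ exceeds $k$, or returns a set $Y$ with
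$$\mu(Y)\le s\quad\text{and}\quad \mu(N(C))\le b-1\ \text{ for every component $C$ of }G-(W\cup Y).$$
Then width $b+s$ can be achieved with at most $n^2$ calls on induced subhypergraphs and polynomial additional time.

*Proof.* Add the vertices one at a time. Putting the new vertex into every bag of the previous decomposition gives width at most $b+s+1$. We use this decomposition in all calls while building a new one.

For a connected set $C$ with $\mu(N(C))\le b-1$, we decompose $G[C\cup N(C)]$ with $N(C)$ inside the root bag. Choose $v\in C$ and call the procedure on $W=N(C)\cup\{v\}$. Take $W\cup(Y\cap C)$ as the root bag.

Each component of $G[C]-(W\cup Y)$ is a component of $G-(W\cup Y)$, and its neighbourhood lies in the root bag. Recurse on these components and attach the results to the root.

Apply this construction to every component of $G$. Each call uses a different vertex $v$, so there are at most $n$ calls and at most $n$ bags. ∎

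## 3. Cuts in arbitrary hypergraphs

Put $h=4k\lceil\log_2(m+1)\rceil$.

**Lemma 7 (extractor).** Given $Z\subseteq V$, one can in polynomial time either certify that $\rho^*(Z)\le2k$ or find $S\subseteq Z$ with $|S|\le h$ and $\rho^*(S)>k$.

*Proof.* Start with weight $y(e)=1$ on every edge, and let $\Phi$ denote the current total weight. Repeat the following step $h$ times.

If $\sum_{e\ni v}y(e)\ge\Phi/(2k)$ for every $v\in Z$, then $2ky/\Phi$ is a fractional cover of $Z$, and we stop. Otherwise record a vertex $v$ violating this inequality, and double the weights of the edges containing $v$.

Each step multiplies $\Phi$ by at most $1+1/(2k)$. Suppose all $h$ steps are completed, and some edge contains $q$ terms of the recorded list. Then $2^q\le m\exp(h/(2k))$, so
$$q<\frac{h}{4k}+\frac{3h}{4k}=\frac hk.$$
By the packing bound, the set $S$ of recorded vertices has $\rho^*(S)>k$. ∎

The next lemma is the key step. It lists all ways in which a cheap separator can split a bag, up to an error set whose cost does not depend on the width of the bag.

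**Lemma 8 (narrowing).** Given $R\subseteq V$ with $\alpha(R)\le a$, one can compute in time $(3h)^a\|H\|^{O(1)}$ a list $\mathcal L(R)$ of at most $(3h)^a$ pairs $(Z,B)$, where $B$ is a labelling, with these properties:

1. For each pair, the sets $Z,B_1,B_2,B_3$ partition $R$, and $\rho^*(Z)\le2k$.
2. If $\rho^*(X)\le k$ and $\chi$ is a side map on $V\setminus X$, then $\chi$ agrees with $B$ for some listed pair $(Z,B)$.

*Proof.* Start with $Z=R$ and with $B$ empty. Apply Lemma 7 to $Z$. If it certifies $\rho^*(Z)\le2k$, output $(Z,B)$. Otherwise it returns a set $S$. Branch over all $v\in S$ and $i\in\{1,2,3\}$, move $N[v]\cap Z$ from $Z$ to $B_i$, and repeat.

The vertices chosen along a branch are distinct and pairwise nonadjacent. Hence the depth is at most $a$.

Now fix $X$ and $\chi$ as in property 2, and suppose $\chi$ agrees with the current $B$. Since $\rho^*(S)>k$, some $v\in S$ lies outside $X$. Every vertex of $N[v]\setminus X$ has value $\chi(v)$. So the branch $(v,\chi(v))$ preserves agreement. ∎

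Since $h\le12k\ln(m+1)$, and $(\ln x)^a\le a!\,x$ for $x\ge1$, we have
$$(3h)^a\le(36ka)^a(m+1).\tag{1}$$

**Lemma 9.** There is a polynomial-time algorithm that, given $U$ and $B$, either fails or returns a set $Y$ that cuts $B$ in $U$ and has $\rho^*(Y)\le2k$. It does not fail if some set $X$ *consisting of terminals* cuts $B$ in $U$ and has $\rho^*(X)\le k$.

*Proof.* Call $(u,v)$ a conflict if $u$ and $v$ are the ends of a bad path in $G[U]$ with no inner terminal. We allow $u=v$. Look for nonnegative $x,y$ satisfying
$$x_u+x_v\ge1\ \text{ for all conflicts }(u,v),\qquad \sum_{e\ni v}y_e\ge x_v\ \text{ for all }v,\qquad\sum_e y_e\le k.$$
A set $X$ as in the statement contains an end of every conflict, so it makes this linear program feasible.

Given a feasible solution, let $Y=\{v:x_v\ge1/2\}$. This set contains an end of every conflict, so it meets every bad path. The weighting $2y$ covers it. ∎

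**Proposition 10.** Suppose we are given a labelling $A$ and a tree decomposition whose bags have independence number at most $w$. Suppose some $X$ with $\rho^*(X)\le k$ cuts $A$ in $V$. Then one can find a set $Y$ that cuts $A$ in $V$ and satisfies

- **(a)** $\rho^*(Y)\le8k^2$, in time $(3h)^{3w}\|H\|^{O(1)}$; or
- **(b)** $\rho^*(Y)\le4k$, in time $(3h)^{kw}|V(T)|^k\|H\|^{O(1)}$.

If no such $X$ exists, each algorithm either returns such a $Y$ or fails.

*Proof.* Fix $X$, and fix a side map $\chi$ on $V\setminus X$ that agrees with $A$.

**(b)** For each union $R$ of at most $k$ bags and each $(Z,B)\in\mathcal L(R)$, apply Lemma 9 to $A\cup B$ in $V\setminus Z$. On success, add $Z$ to the result and return it.

By Lemma 5, some such $R$ contains $X$. By Lemma 8, $\chi$ agrees with $B$ for some $(Z,B)\in\mathcal L(R)$. For that pair, $X\setminus Z$ consists of terminals and cuts $A\cup B$ in $V\setminus Z$. So that call succeeds.

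**(a)** We choose the bags by dynamic programming. Let $V_t$ be the union of the bags in the subtree rooted at $t$. A *state* is a triple $(t,Z,B)$ with $(Z,B)\in\mathcal L(\beta(t))$. Working bottom-up, we try to give each state an integer value $c$ and a set $Y$ such that
$$Z\subseteq Y,\qquad\rho^*(Y)\le4kc,\qquad Y\text{ cuts }A\cup B\text{ in }V_t.\tag{2}$$

*Transitions.* For a state $(t,Z,B)$, try every choice of zero, one or two states $(t_j,Z^j,B^j)$ that already have values $c_j$ and sets $Y_j$. We require the $t_j$ to be proper descendants of $t$ with disjoint subtrees.

The *piece* of this choice consists of the nodes in the subtree of $t$ that are not proper descendants of any $t_j$. Let $U$ be the union of its bags, and put
$$B'=A\cup B\cup\bigcup_jB^j,\qquad Z'=Z\cup\bigcup_jZ^j.$$
Apply Lemma 9 to $B'$ in $U\setminus Z'$. If it returns $Y_0$, the transition offers
$$c=1+\sum_jc_j,\qquad Y=Y_0\cup Z\cup\bigcup_jY_j.$$
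The state keeps an offer of least value. Each transition involves at most three states, which gives the stated running time.

*Every offer satisfies (2).* The cost bound holds because $Y_0$ and $Z$ each cost at most $2k$.

Since $Z'\subseteq Y$, there is a side map on $U\setminus Y$ agreeing with $B'$. For each $j$ there is also a side map on $V_{t_j}\setminus Y$ agreeing with $A\cup B^j$.

Consider a vertex of $V_{t_j}\setminus Y$ that also lies in the domain of another of these maps. It belongs to $\beta(t_j)\setminus Z^j$. So it lies in $U$ and has a label in $B^j$, and the maps on $U\setminus Y$ and $V_{t_j}\setminus Y$ both give it that label. Thus all the maps coincide wherever they overlap.

Every edge of $G[V_t]$ lies within $U$ or within some $V_{t_j}$. The union of the maps is therefore a side map on $V_t\setminus Y$, and it agrees with $A\cup B$.

*Some root state has value at most $2k$.* By Lemma 5, choose at most $k$ nodes whose bags cover $X$. Close this set under least common ancestors and add the root. The resulting set $M$ has at most $2k$ nodes. For each $t\in M$, choose a state whose labelling agrees with $\chi$.

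Each child subtree of a node $t\in M$ contains at most one topmost node of $M$. So $t$ has at most two nearest proper descendants $t_j$ in $M$. Consider the transition that uses the chosen states at $t$ and at these $t_j$.

The only nodes of $M$ in its piece are $t$ and the $t_j$. Every tree path leaving the piece passes through one of them. A vertex of $X\cap U$ occurs both in a bag of the piece and in a bag of $M$, so it lies in $\beta(t)$ or in some $\beta(t_j)$.

Hence $X\cap(U\setminus Z')$ consists of terminals of $B'$. It cuts $B'$ in $U\setminus Z'$, as $\chi$ shows. Lemma 9 therefore succeeds.

By induction, the chosen state at $t$ has value at most the number of nodes of $M$ in the subtree of $t$. We return the set of a root state of value at most $2k$. By (2), it cuts $A$ in $V$ and costs at most $8k^2$. ∎

## 4. Exact cuts in semi-ladder-free hypergraphs

In this section $H$ is $d$-semi-ladder-free. Fix integers $1\le\theta\le\ell$. For a tuple $\mathbf e=(e_1,\dots,e_\ell)\in E^\ell$, let $X(\mathbf e)$ be the set of vertices lying in at least $\theta$ of its entries. For $\theta=1$ this is the union of the entries.

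**Proposition 11.** Suppose we are given a labelling $A$ and a tree decomposition whose bags have independence number at most $w$. In time $f(d,w,\ell)\|H\|^{O(1)}$, for a computable $f$, one can find $\mathbf e$ such that $X(\mathbf e)$ cuts $A$ in $V$, or decide that none exists.

### Candidate sets

Following [4], we maintain sets $P_1,\dots,P_\ell\subseteq E$ that only shrink. The *candidates* are the tuples in $P_1\times\dots\times P_\ell$. A branch is abandoned if some $P_i$ becomes empty.

An index $i$ is *open* for a vertex $v$ if some edge of $P_i$ misses $v$. The vertex is *forced* if at least $\theta$ indices are not open for it. Equivalently, $v\in X(\mathbf e)$ for every candidate $\mathbf e$. For an unforced vertex $v$ we use two operations.

- *Include $v$* at an open index $i$: delete from $P_i$ the edges that miss $v$.
- *Exclude $v$*: for every open index $i$, delete from $P_i$ the edges that contain $v$.

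A candidate that survives no inclusion of $v$ survives its exclusion. After the exclusion, no candidate $\mathbf e$ has $v\in X(\mathbf e)$.

**Lemma 12 (the progress argument of [4]).** A branch contains fewer than $\ell d$ inclusions.

*Proof.* Suppose $v_1,\dots,v_d$ are included at the same index, in this order. Let $e_a$ be an edge deleted when $v_a$ is included. Then $v_a\notin e_a$, and $v_a\in e_b$ for $b>a$. This is a semi-ladder of height $d$. ∎

Separators also require a bound on the number of exclusions. The next lemma supplies it.

**Lemma 13.** There is a computable $g(\ell,d)$ with the following property. Fix $U$ and $A$. Consider a sequence of pairs $(\mathbf e^a,Q_a)$ in which $X_a=X(\mathbf e^a)$ cuts $A$ in $U$ and $Q_a$ is a bad path in $G[U]$. Suppose that

1. $X_a$ contains no inner vertex of $Q_a$, and
2. $X_b$ contains no end of $Q_a$ whenever $a<b$.

Then the sequence has fewer than $g(\ell,d)$ terms.

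*Proof.* Suppose the sequence is sufficiently long. We repeatedly pass to subsequences and renumber.

*Step 1: we may assume that condition 2 holds for all $a\ne b$.* Order the ends of each path. Give a pair $a<b$ the colour 0 if $X_a$ contains no end of $Q_b$. Otherwise choose an end $u_b\in X_a$ of $Q_b$. Colour the pair by which end this is, together with the set $I=\{i:u_b\in e_i^a\}$.

Suppose a subsequence of length $2\ell d$ is homogeneous in a nonzero colour. Then $|I|\ge\theta$. For each $j\le\ell d$, condition 2 gives $u_{2j-1}\notin X_{2j}$. So $u_{2j-1}\notin e_i^{2j}$ for some $i\in I$.

At least $d$ values of $j$ share the same $i$. For $j<j'$, homogeneity gives $u_{2j'-1}\in e_i^{2j}$. Listing these values of $j$ in decreasing order yields a semi-ladder of height $d$, a contradiction.

Ramsey's theorem now gives a long subsequence of colour 0. In it, for all $a\ne b$, the set $X_b$ meets $Q_a$, and only in inner vertices.

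*Step 2: make the intersections uniform.* Fix side maps $\chi_a$ on $U\setminus X_a$ that agree with $A$. By condition 1, $\chi_a$ is constant on the inner vertices of $Q_a$. Some end of $Q_a$ has a label different from this constant. Orient $Q_a$ away from that end. After passing to a subsequence and renaming labels, every $Q_a$ starts in $A_1$, and $\chi_a$ equals 2 on its inner vertices.

For $a\ne b$, let $x_{ab}$ be the first vertex of $Q_a$ in $X_b$. Put $I_{ab}=\{i:x_{ab}\in e_i^b\}$, so that $|I_{ab}|\ge\theta$. By Ramsey's theorem, we may assume that the sequence has length $\ell d+1$, that $I_{ab}=I^+$ for all $a<b$, and that $I_{ab}=I^-$ for all $a>b$.

*Step 3: find a semi-ladder.* We claim that if $a,b,c$ are distinct and $I_{ac}=I_{bc}$, then $x_{ac}$ does not strictly precede $x_{ab}$ on $Q_a$.

Otherwise $Q_a$ reaches $x_{ac}$ from $A_1$ without meeting $X_b$, so $\chi_b(x_{ac})=1$. Also $\chi_b(x_{bc})=2$, because $x_{bc}$ is an inner vertex of $Q_b$. But both vertices lie in the edge $e_i^c$ for any $i\in I_{ac}$. This contradiction proves the claim.

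For $1<a<c$ we have $I_{ac}=I_{1c}$ and $I_{a1}=I_{c1}$. Applying the claim twice gives $x_{a1}=x_{ac}$. Hence $x_{a1}\in e_i^c$ for all $c>a$ and all $i\in I^+$.

On the other hand, $x_{a1}\notin X_a$ by condition 1. So $x_{a1}\notin e_i^a$ for some $i\in I^+$. At least $d$ of the $\ell d$ indices $a>1$ share the same $i$. The corresponding pairs $(x_{a1},e_i^a)$ form a semi-ladder of height $d$, a contradiction. ∎

### Proof of Proposition 11

Give each edge of $H$ a *home*, which is a node whose bag contains it. An *instance* $(U,A,P,F)$ consists of a vertex set $U$, a labelling $A$, candidate sets $P=(P_1,\dots,P_\ell)$ and a subtree $F$ of $T$. Each index $i$ is designated as one of the following:

- *free*, in which case all edges of $P_i$ have their home in $F$;
- *pinned* at a node $p_i$, in which case $e\cap U\subseteq\beta(p_i)$ for all $e\in P_i$.

A *solution* is a candidate $\mathbf e$ such that $X(\mathbf e)$ cuts $A$ in $U$. Initially $U=V$, $F=T$, every $P_i$ equals $E$, and all indices are free. Shrinking candidate sets and adding terminals never create new solutions. So it suffices to check that each branching preserves a solution if one exists.

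**Base case.** If $F$ is a single node, pin all free indices there. Now suppose all indices are pinned.

If the forced vertices cut $A$ in $U$, return any candidate. Otherwise take a shortest bad path in $G[U]$ that avoids them. It is induced, so it has at most $2w$ vertices in any bag.

For any solution $\mathbf e$, the set $X(\mathbf e)$ contains a vertex of this path, and that vertex lies in $\bigcup_i\beta(p_i)$. There are at most $2w\ell$ such vertices. Branch over all their inclusions and repeat. Lemma 12 bounds the depth.

**General case.** Since $T$ has maximum degree at most three, some edge $t_1t_2$ splits $F$ into subtrees $F_1,F_2$, each with at most three quarters of its nodes. Choose this edge by a fixed rule depending only on $F$. It splits $T$ into $T_1\supseteq F_1$ and $T_2\supseteq F_2$, with $t_j\in T_j$.

Let $U_j$ consist of the vertices of $U$ that occur in bags of $T_j$. Put $S=U_1\cap U_2$, so that $S\subseteq\beta(t_1)\cap\beta(t_2)$.

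For each free index $i$, guess $\sigma(i)\in\{1,2\}$, and keep in $P_i$ only the edges with home in $F_{\sigma(i)}$. For a pinned index, define $\sigma(i)$ by $p_i\in T_{\sigma(i)}$. Then
$$e\cap U\subseteq U_{\sigma(i)}\quad\text{for all }e\in P_i.\tag{3}$$

If all free indices receive the same value $j$, recurse on $(U,A,P,F_j)$. Otherwise run the following two phases.

*Phase 1: label $S$.* Set $Z=S$. While $Z$ contains an unforced vertex, choose one, say $v$, and branch over these options:

- include $v$ at an open index;
- choose a label $c$, add $N[v]\cap Z$ to $A_c$, and remove these vertices from $Z$.

Finally, add the remaining vertices of $Z$, which are all forced, to $A_1$.

Consider a solution $\mathbf e$ with side map $\chi$. If $v\in X(\mathbf e)$, it survives some inclusion. Otherwise it survives the choice $c=\chi(v)$. The vertices used in labelling steps are independent, so the depth is at most $\ell d+w$. Afterwards every vertex of $S$ is a terminal.

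*Phase 2: reconcile the two sides.* For $j=1,2$, solve $(U_j,A,P,F_j)$ recursively. In this call, the free indices with $\sigma(i)\ne j$ become pinned at $t_j$, which is valid by (3). Both calls have fewer free indices. If either has no solution, then neither does the current branch.

Otherwise let $\mathbf e^1,\mathbf e^2$ be the solutions returned. Define a candidate $\mathbf e$ by $e_i=e_i^{\sigma(i)}$, and return it if it is a solution.

If it is not, let $Q$ be a shortest bad path in $G[U]-X(\mathbf e)$. It has no inner terminal, so it has no inner vertex in $S$. Hence $Q$ lies in some $U_j$, with its inner vertices in $U_j\setminus S$. By (3), the sets $X(\mathbf e)$ and $X(\mathbf e^j)$ coincide on $U_j\setminus S$. Thus $X(\mathbf e^j)$ contains no inner vertex of $Q$.

The ends of $Q$ are unforced, since they avoid $X(\mathbf e)$. Branch by including one end at an open index, or by excluding both ends. Every candidate survives some branch. Then repeat Phase 2.

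The labelling does not change during Phase 2. Along one branch, the exclusion steps with a given $j$ therefore produce pairs $(\mathbf e^j,Q)$ that satisfy the hypotheses of Lemma 13 in $U_j$. So Phase 2 has depth at most $\ell d+2g(\ell,d)$.

**Running time.** There is a computable $c=c(d,w,\ell)$ such that each call spends time $c\|H\|^{O(1)}$ outside its recursive calls. For each $j$, it makes at most one call on $F_j$ with the same number of free indices, and at most $c$ calls on $F_j$ with fewer.

The subtrees $F$ form a fixed hierarchy with $O(n)$ members and depth $\Delta=O(\log n)$. The number of free indices drops at most $\ell$ times along any chain of calls. So each subtree receives at most $(c\Delta+1)^\ell$ calls. Since $(\ln n)^\ell\le\ell!\,n$, the stated bound follows. ∎

## 5. Proofs of Theorems 1 and 3

### From cuts to fractional decompositions

Suppose a cut algorithm finds a cut $Y$ with $\rho^*(Y)\le s$ whenever a cut $X$ with $\rho^*(X)\le k$ exists. It may use an auxiliary decomposition. We implement the procedure of Lemma 6 with
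$$b=2s+6k+2,$$
and so achieve width $3s+6k+3-1=3s+6k+2$. The auxiliary bags have independence number at most $w=3s+6k+3$.

Given $W$ with $\rho^*(W)\le b$, compute $\mathcal L(W)$. Run the cut algorithm on $A$ for every $(Z,A)\in\mathcal L(W)$ that satisfies $\rho^*(A_i)\le b/2+k$ for all $i$. Return any cut found. If none is found, report that $\mathrm{fhw}(H)>k$.

Suppose $\mathrm{fhw}(H)\le k$. Apply Lemma 4 to an optimal decomposition, with the edges weighted by an optimal fractional cover of $W$. We obtain $X$ and $\chi$ with $\rho^*(X)\le k$ and $\rho^*(W\cap\chi^{-1}(i))\le b/2$ for all $i$.

By Lemma 8, $\chi$ agrees with $A$ for some $(Z,A)\in\mathcal L(W)$. Then $A_i\subseteq X\cup(W\cap\chi^{-1}(i))$, so this pair passes the test. Moreover $X$ cuts $A$. Hence a cut is found.

Conversely, let $Y$ be a cut found for a pair $(Z,A)$, and let $C$ be a component of $G-(W\cup Y)$. The vertices of $N(C)\setminus Y$ lie in $W$ and in one component of $G-Y$. So $N(C)\subseteq Y\cup Z\cup A_i$ for some $i$, and
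$$\rho^*(N(C))\le s+2k+(b/2+k)=b-1,$$
as Lemma 6 requires.

### Proof of Theorem 1

For (a), use Proposition 10(a), with $s=8k^2$ and $b,w=O(k^2)$. For (c), use Proposition 10(b), with $s=4k$ and $b,w=O(k)$. In both cases the running time follows from (1).

For (b), run algorithm (a) if $k^2\log k\le\log\|H\|$. It then takes polynomial time. Otherwise $k\ge2$ and $\log n<k^2\log k$. In this case run the polynomial-time algorithm of [9, Theorem 1.1], which achieves width $O(k\log k\log n)=O(k^3\log^2k)$. ∎

### Proof of Theorem 3

*Generalized width.* Use Lemma 6 with $b=2k+1$ and $s=k$, carrying explicit edge covers through its recursion. Thus $W$ comes with a covering list of $2k+1$ edges, possibly with repetitions.

Try every partition of this list into three groups of at most $k$ edges. Let $A_i$ be the union of group $i$, and apply Proposition 11 with $\ell=k$ and $\theta=1$. If it finds a cut $Y$, then each component $C$ of $G-(W\cup Y)$ has $N(C)\subseteq Y\cup A_i$ for some $i$. This gives an explicit cover of $N(C)$ by at most $2k$ edges.

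Suppose $\mathrm{ghw}(H)\le k$. Lemma 4 gives a set $X$ with $\rho(X)\le k$ and a side map in which each side meets at most $k$ listed edges. The listed edges meeting no side lie in $X$. Since $2k+1\le3k$, they can be distributed among the three groups without exceeding $k$ in any group.

For this partition, any $k$ edges covering $X$ give a cut. So if no cut is found, we may report that $\mathrm{ghw}(H)>k$.

*Fractional width.* Consider the set system on $E$ formed by the sets $\{e:v\in e\}$ for $v\in V$. Its VC-dimension is less than $d$, because $d$ shattered edges would give a semi-ladder of height $d$.

We use the Vapnik–Chervonenkis theorem [17]. There is an absolute constant $C_0$ such that the following holds for every finite set system of VC-dimension at most $d$, every probability distribution on its points, and every $0<\varepsilon\le1/2$. For each integer $\ell\ge C_0d\varepsilon^{-2}\log(d/\varepsilon)$, there is a list of $\ell$ points whose relative frequency in each set is within $\varepsilon$ of the probability of that set.

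Take $\varepsilon=1/(2k)$, and choose such an $\ell$ of the form $2k\theta$, depending only on $k$ and $d$.

If $\rho^*(X)\le k$, then some distribution on edges covers each vertex of $X$ with probability at least $1/k$. Hence $X\subseteq X(\mathbf e)$ for some $\mathbf e\in E^\ell$. Conversely, $\rho^*(X(\mathbf e))\le\ell/\theta=2k$ for every $\mathbf e$.

Proposition 11 is therefore a cut algorithm with $s=2k$. This gives width $12k+2$. ∎

## 6. Proof of Theorem 2

Lin [12] proved that the following problem is W[1]-hard with parameter $r$: given a graph $F$, distinguish the case that it has a clique of size $r$ from the case that all its cliques have size less than $r/2$. Let $V(F)=[p]$ and $r\ge2$.

Fix a multiple $D$ of 4 with $D\ge32C$, and put
$$t=4D,\qquad L=(1+D/4)\,r^D,\qquad k=t^2r^D.$$
We build a gadget that can be cut at cost $r^D$ in the first case, but only at cost at least $L$ in the second. We then use many copies of it.

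### Construction

A *clash* is a pair $\{(j,x),(j',x')\}$, where $j,j'\in[r]$ are distinct and $x,x'\in[p]$ are equal or nonadjacent in $F$. Let $\mathcal C$ be the set of clashes. Let $S_{j,x}$ consist of the clashes that contain some $(j,y)$ with $y\ne x$. If $x_1,\dots,x_r$ form an $r$-clique, then the sets $S_{j,x_j}$ cover $\mathcal C$.

We use two kinds of edges. *Small* edges have two vertices, and *big* edges are specified below. A *joint* is a nonempty vertex set made into a clique by small edges.

We define a gadget $\Gamma_i$ between two disjoint end joints $J,J'$. Each of its big edges has a *type* in $[r]^i$.

The gadget $\Gamma_0$ has one new vertex $z$, joined to all of $J\cup J'$ by small edges. Its only big edge is $\{z\}$, which has the empty type.

The gadget $\Gamma_{i+1}$ is built as follows.

1. Add a new set $K=\mathcal C\times[r]^i$, joined completely to $J\cup J'$ by small edges.
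2. For each $j\in[r]$, form a chain of joints $J=J_{j,0},J_{j,1},\dots,J_{j,p}=J'$. Its inner joints are new and have size $L$.
3. Place a fresh copy of $\Gamma_i$, called copy $(j,x)$, between $J_{j,x-1}$ and $J_{j,x}$.
4. Replace each big edge $e$ of type $\tau$ in copy $(j,x)$ by $e\cup(S_{j,x}\times\{\tau\})$, and give it type $(j,\tau)$.

Big edges contain no vertex of any joint.

To obtain $H$, take $t$ disjoint joints of size $tL$, called *hubs*, and place a fresh $\Gamma_D$ between every two of them. For fixed $D$, the construction takes time polynomial in $p$ and $r$, and $k$ depends only on $r$.

### If $F$ has an $r$-clique, then $\mathrm{fhw}(H)\le k$

Let $x_1,\dots,x_r$ be the clique. We prove two statements by induction on $i\le D$. Both are immediate for $i=0$.

**(i)** *In $\Gamma_i$, the end joints are separated by a set that avoids all joints and is covered by $r^i$ big edges, one of each type.*

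For $\Gamma_{i+1}$, take $K$ together with the separators of the copies $(j,x_j)$. This cuts every chain. The extended covering edges of these copies have all $r^{i+1}$ types. They also cover $K$, because the sets $S_{j,x_j}$ cover $\mathcal C$.

**(ii)** *$\Gamma_i$ has a tree decomposition in which each bag consists of $J\cup J'$ and a set covered by at most $1+3iL$ edges.*

For $\Gamma_{i+1}$, link the decompositions of consecutive copies along each chain. Link the chains into one tree, and add $K\cup J\cup J'$ to every bag. Covering $K$ takes at most $r^{i+1}\le L$ edges, by the proof of (i). Covering those end joints of a copy that differ from $J$ and $J'$ takes at most $2L$ edges.

Now let $X$ be the union of the separators from (i) over all gadgets between hubs. Then $\rho(X)\le k/2$. Each component of $G-X$ contains at most one hub and is disjoint from the others.

A component containing a hub lies within the gadgets at that hub. Restrict their decompositions from (ii) to the component and link them. This is valid because the hub is in every bag. A component without a hub lies in a single gadget, whose decomposition we restrict.

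In both cases each bag is covered by at most $tL+4DL$ edges. This is at most $k/4$, because $L\le Dr^D/2$. Adding $X$ to all bags and linking the trees gives $\mathrm{fhw}(H)\le\mathrm{ghw}(H)\le k$.

### If all cliques of $F$ have size less than $r/2$, then $\mathrm{fhw}(H)>Ck$

**Claim.** Suppose $X$ separates the end joints of $\Gamma_i$ and contains no joint of $\Gamma_i$ entirely, including the end joints. Then $X$ contains a set $I$ of at least $(1+i/4)r^i$ non-joint vertices of $\Gamma_i$ such that every big edge contains at most one vertex of $I$.

*Proof.* For $i=0$, take $I=\{z\}$.

In $\Gamma_{i+1}$ we have $K\subseteq X$, since both end joints have vertices outside $X$. Each chain $j$ contains a copy $(j,x_j)$ in which $X$ separates the two end joints. Otherwise, paths through consecutive copies could be joined, since every joint minus $X$ is a nonempty clique. Let $I_j$ be the set that induction provides in this copy.

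Take a maximal family $M$ of disjoint clashes among $(1,x_1),\dots,(r,x_r)$. The unused members form a clique of $F$, so $|M|>r/4$. Put
$$I=\bigcup_jI_j\ \cup\ (M\times[r]^i).$$
Then $|I|\ge(1+(i+1)/4)r^{i+1}$.

Consider a big edge of type $(j,\tau)$ from copy $(j,x)$.

- If $x=x_j$, then $S_{j,x}\cap M=\varnothing$. The edge meets $I$ only within $I_j$, hence at most once.
- If $x\ne x_j$, the edge misses every $I_{j'}$. At most one clash of $M$ involves the index $j$, so the edge again meets $I$ at most once.

This proves the claim. ∎

Take any tree decomposition of $H$, and apply Lemma 4 with weight 1 on each hub. We obtain a bag $X$ and a side map in which each side meets at most $t/2$ hubs. Each hub meets at most one side. So at least $t^2/4$ pairs of hubs meet no common side, and $X$ separates each such pair within its gadget.

In every hub, reserve disjoint blocks of $L$ vertices, one for each incident gadget. For each separated pair, select $L$ vertices of $X$ as follows.

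- If one of the two hubs lies entirely in $X$, select its block for this gadget.
- Otherwise, if an inner joint of the gadget, at any level, lies entirely in $X$, select that joint.
- Otherwise, select $L$ vertices of the set given by the claim.

Selections for different pairs are disjoint. A big edge belongs to a single gadget and avoids all joints, so it contains at most one selected vertex. A small edge contains at most two. The packing bound gives
$$\rho^*(X)\ge\frac{t^2L}{8}>\frac{D}{32}\,k\ge Ck.$$
This proves Theorem 2. ∎

Unless FPT = W[1], the best fixed-parameter approximation ratio for fractional hypertree width is therefore unbounded, and by Theorem 1 it is $O(k)$. We leave its exact growth open.

## References

1. É. Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558, 2026.
2. H. Brönnimann and M. T. Goodrich. Almost optimal set covers in finite VC-dimension. *Discrete Comput. Geom.*, 1995.
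3. C. Dallard, F. V. Fomin, P. A. Golovach, T. Korhonen and M. Milanič. Computing tree decompositions with small independence number. ICALP 2024.
4. J. Dreier, R. Ganian, M. Gründel, R. Sharma and S. Wietheger. Solving SAT via treewidth backdoors in linear time: beyond sparsity. arXiv:2610.18540, 2026.
5. G. Fabiański, Mi. Pilipczuk, S. Siebertz and S. Toruńczyk. Progressive algorithms for domination and independence. STACS 2019.
6. G. Gottlob, M. Lanzinger, R. Pichler and I. Razgon. Complexity analysis of generalized and fractional hypertree decompositions. *J. ACM*, 2021.
7. M. Grohe and D. Marx. Constraint solving via fractional edge covers. *ACM Trans. Algorithms*, 2014.
8. S. Guillemot. Parameterized covering in semi-ladder-free hypergraphs. *ACM Trans. Comput. Theory*, 2025.
9. V. Korchemna, D. Lokshtanov, S. Saurabh, V. Surianarayanan and J. Xue. Efficient approximation of fractional hypertree width. FOCS 2024; arXiv:2409.20172.
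10. M. Lanzinger and I. Razgon. FPT approximation of generalised hypertree width for bounded intersection hypergraphs. STACS 2024; arXiv:2309.17049.
11. M. Lanzinger, I. Razgon and D. Unterberger. FPT parameterisations of fractional and generalised hypertree width. arXiv:2507.11080.
12. B. Lin. Constant approximating $k$-Clique is W[1]-hard. STOC 2021.
13. D. Marx. Approximating fractional hypertree width. *ACM Trans. Algorithms*, 2010.
14. Ma. Pilipczuk and M. Wahlström. Directed multicut is W[1]-hard, even for four terminal pairs. SODA 2016.
15. I. Razgon. Constant ratio FPT approximation of hypertree width parameters for hypergraphs of bounded rank. arXiv:2212.13423.
16. N. Robertson and P. D. Seymour. Graph minors XIII: The disjoint paths problem. *J. Combin. Theory Ser. B*, 1995.
17. V. N. Vapnik and A. Ya. Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. *Theory Probab. Appl.*, 1971.
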